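\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{defn}[subsection]{Definition}

\newcommand{\bA}{\mathbf{A}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\rbar}{\overline{r}}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\chibar}{\overline{\chi}}
\newcommand{\epsbar}{\overline{\epsilon}}
\newcommand{\Qpbar}{\overline{\bQ}_p}
\DeclareMathOperator{\Sym}{Sym}
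\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}
\title[Connectedness and base change]{Connectedness of Hecke algebras and base change for symmetric power liftings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We give a short proof of the theorem of Clozel, Newton and Thorne that the symmetric power liftings of a non-CM Hecke eigenform of weight $k \geq 2$ admit base change to every totally real field. In place of eigenvarieties, it uses an elementary connectedness theorem for the Hecke algebra of a definite quaternion algebra. The same argument applies to regular algebraic Hilbert modular forms over any totally real ground field.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
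\tableofcontents

\section{Introduction}

Let $F / F_0$ be an extension of totally real number fields, not assumed to be soluble or even Galois. Our purpose is to give a short proof of the following result.

\begin{theorem}\label{thm_main}
Let $n \geq 1$, and let $\pi$ be a non-CM, cuspidal, regular algebraic automorphic representation of $\GL_2(\bA_{F_0})$. Then $\GL_n(\bA_F)$ has a cuspidal, regular algebraic automorphic representation $\Pi$ satisfying
\[ \rec_{F_w}(\Pi_w) \cong \Sym^{n-1} \rec_{F_{0,v}}(\pi_v)|_{W_{F_w}} \]
for every place $v$ of $F_0$ and every place $w | v$ of $F$.
\end{theorem}

The case $F_0 = \bQ$ is the main theorem of \cite{CNT}, and we know of two proofs of it. The proof in \cite{CNT} extends the method of \cite{NT21a, NT21b}. Functoriality is continued along the eigencurve, by means of eigenvarieties for unitary groups, a classicality theorem, and the work of Buzzard--Kilford \cite{BK05}; forms of general level are then reached by a patching argument and two inductions on the ramification. The other proof combines Dieulefait's base change theorem \cite{Die12, Die15}, whose chains of congruences end in explicitly computed spaces of newforms, with symmetric power functoriality for Hilbert modular forms \cite{NT22}, which passes through new cases of tensor product functoriality. We need none of these steps, and a general ground field costs us nothing extra. In this generality the theorem appears to be new even for $n = 2$. The closest result known to us is that of Dieulefait and Guill\'an-Rial \cite{DG26}, who treat forms of odd level and trivial character over five real quadratic fields, with the help of machine computation.

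We too transport functoriality along a chain of congruences, starting from one form for which it is known. The simplification is that most of the chain does not have to be constructed. There are two points:
\begin{itemize}
\item Under mild conditions, the forms of weight 2 with given tame supercuspidal types are all linked by congruences (Theorem \ref{thm_connected}). An idempotent of the integral Hecke algebra acts on functions on the class set of a definite quaternion algebra. Its diagonal entries are algebraic integers with all their conjugates in $[0,1]$. It is therefore the characteristic function of a subset, and strong approximation shows that this subset is trivial.
\item After soluble base change, three congruences modulo large primes bring any two non-CM forms into a single space of this kind. The types can be chosen so that every congruence within that space, whatever its characteristic, is covered by a known lifting theorem (Theorem \ref{thm_propagation}).
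\end{itemize}
It then remains to find one example, which we do in \S \ref{sec_dihedral}. The deep results that we quote are the lifting and level-raising theorems stated below as Theorems \ref{thm_types}, \ref{thm_lifting}, \ref{thm_raising} and \ref{thm_reducible}. Each of them, or a close variant, is also an input to \cite{CNT}.

Several of the ideas are borrowed. The use of `safe' chains of congruences is due to Dieulefait. Dieulefait and Pacetti \cite{DP15} proposed obtaining such chains from the connectedness of Hecke algebras, adapting Mazur's argument with the polarized Jacobian \cite[II.10.6]{Maz77}; their chains are not known to be safe at every link. What Theorem \ref{thm_connected} adds is that the supercuspidal types stay fixed. Its proof is a relative of the Eichler--Kneser theorem on orthogonal decompositions of definite lattices \cite{Kne54}. Our auxiliary places are the `good dihedral' primes of Khare--Wintenberger \cite{KW09}, variants of which control residual images in \cite{NT21b, NT22}. Finally, the example in \S \ref{sec_dihedral} is produced by the method of \cite{CT14, NT21a} and \cite[\S 5]{CNT}; for us, a single level-raising step is enough.

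\subsection*{Notation}
Number fields are subfields of $\overline{\bQ}$, and $E$ always denotes a totally real one. A \emph{form over $E$} is a cuspidal, regular algebraic automorphic representation of $\GL_2(\bA_E)$. We use the following symbols, normalized as in \cite{NT21b}.

\medskip
\begin{tabular}{|p{0.2\textwidth}|p{0.68\textwidth}|}
\hline
Symbol & Meaning \\ \hline
$G_v$, $I_v$, $\Frob_v$, $q_v$ & Decomposition group, inertia group, geometric Frobenius lift and norm of a finite place $v$ \\ \hline
$\epsilon$ & $p$-adic cyclotomic character, of Hodge--Tate weight $-1$ \\ \hline
$\iota$ & An isomorphism $\Qpbar \to \bC$ \\ \hline
$\rec$, $\St_n$ & Local Langlands correspondence, Steinberg representation \\ \hline
$r_{\Pi, \iota}$, $\rbar_{\Pi, \iota}$ & Galois representation attached to $\Pi$, and its semisimplified reduction \\ \hline
$E\langle S \rangle$ & Compositum of the (finitely many) quadratic extensions of $E$ unramified at all finite places outside a finite set $S$ \\ \hline
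\end{tabular}
\medskip

A Galois representation is \emph{automorphic} if it is $r_{\Pi,\iota}$ for a cuspidal, regular algebraic, polarizable $\Pi$. We use local-global compatibility at all finite places without comment (\cite[Theorem 2.1.1]{BLGGT}, \cite{Car14}). A form $\pi$ is \emph{normalized} if it has parallel weight 2 and trivial central character; then $r_{\pi,\iota}$ has Hodge--Tate weights $\{0,1\}$ and determinant $\epsilon^{-1}$. A local representation with these weights is \emph{ordinary} if it is an extension of $\psi_2 \epsilon^{-1}$ by $\psi_1$, with $\psi_1, \psi_2$ finitely ramified. The \emph{inertial type} of a local representation is the restriction to inertia of its Weil--Deligne representation, monodromy operator included. Two forms $\pi, \pi'$ are \emph{congruent} if $\rbar_{\pi,\iota} \cong \rbar_{\pi',\iota}$ for some $p$ and $\iota$.

\section{Preliminaries}

If $\pi$ is a non-CM form, then the image of $r_{\pi,\iota}$ has Zariski closure containing $\SL_2$. Its symmetric powers are therefore irreducible on every open subgroup, and a base change of $\pi$ is again non-CM.

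\begin{lemma}\label{lem_existence}
Let $\pi$ be a non-CM form over $E$, let $L / E$ be a totally real extension, and let $m \geq 1$.
\begin{enumerate}
\item The automorphy of $\Sym^{m-1} r_{\pi,\iota}|_{G_L}$ does not depend on $(p, \iota)$. It is unaffected on replacing $L$ by a soluble Galois extension which is totally real or CM.
\item If $\Sym^{m-1} r_{\pi,\iota}|_{G_L} \cong r_{\Pi,\iota}$, then $\rec_{L_w}(\Pi_w) \cong \Sym^{m-1} \rec_{E_v}(\pi_v)|_{W_{L_w}}$ for all places $w | v$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) follows from the Chebotarev density theorem and from soluble base change and descent (\cite{AC89}, \cite[Lemma 2.2.2]{BLGGT}). At finite places, (2) is local-global compatibility. It follows that the central character of $\Pi$ is the expected one, so the two parameters have the same determinant at a real place too. There each restricts on $\bC^\times$ to a sum of characters $z^{a_j} \overline{z}^{b_j}$ with $a_j + b_j$ constant \cite[Lemme 4.9]{Clo90}, where $\{a_j\} = \{b_j\}$ is a set of $m$ distinct numbers determined by the Hodge--Tate weights. The two restrictions thus agree. This determines the 2-dimensional summands. There is at most one further summand, a character, and it is fixed by the determinant.
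\end{proof}

We will often use the existence of soluble, totally real Galois extensions of $E$ with prescribed Galois completions at finitely many finite places \cite[Lemma 4.1.2]{CHT08}. Our congruences will be supplied by the following case of \cite[Th\'eor\`eme 3.2.2]{BD14}, which builds on \cite{Gee11}.

\begin{theorem}\label{thm_types}
Let $p > 5$ and let $\rhobar = \rbar_{\pi,\iota}$ for a form $\pi$ over $E$. Suppose that $\det \rhobar = \epsbar^{-1}$ and that $\rhobar|_{G_{E(\zeta_p)}}$ is irreducible. Let $P$ be a finite set of finite places, containing those above $p$ and those where $\rhobar$ ramifies. For $v \in P$, let $\rho_v$ be a lift of $\rhobar|_{G_v}$ of determinant $\epsilon^{-1}$, crystalline with Hodge--Tate weights $\{0,1\}$ if $v | p$.

Then there is a normalized form $\pi'$ over $E$, unramified outside $P$ and above $p$, such that $\rbar_{\pi',\iota} \cong \rhobar$ and $r_{\pi',\iota}|_{G_v}$ has the inertial type of $\rho_v$ for each $v \in P$. Moreover, $r_{\pi',\iota}$ is ordinary at each $v | p$ for which $\rho_v$ is ordinary.
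\end{theorem}

If $v \nmid p$ and $\rhobar|_{G_v}$ is trivial, one possible $\rho_v$ is the extension of $\epsilon^{-1}$ by $1$ defined by $p$ times the Kummer cocycle of a uniformizer. We call it the \emph{Steinberg lift}. It makes $\pi'_v$ an unramified quadratic twist of $\St_2$, and the twist is trivial because $\rhobar|_{G_v}$ is.

We next collect the lifting theorems for irreducible $\rhobar$.

\begin{theorem}\label{thm_lifting}
Let $L / E$ be a totally real extension and let $m \geq 2$. Let $\pi, \pi'$ be forms over $E$, put $\rho = r_{\pi,\iota}|_{G_L}$ and $\rho' = r_{\pi',\iota}|_{G_L}$, and suppose that $\rhobar \cong \rhobar'$.
\begin{enumerate}
\item Suppose that $p \geq 2m+2$, that $\Sym^{m-1} \rhobar|_{G_{L(\zeta_p)}}$ is irreducible, and that $\rho, \rho'$ are potentially diagonalizable above $p$. If $\Sym^{m-1} \rho'$ is automorphic, then so is $\Sym^{m-1} \rho$.
\item Suppose that $\pi, \pi'$ are normalized and non-CM, that no local component of either is a twist of $\St_2$, and that $\rho, \rho'$ are non-ordinary at every place above $p$. Suppose that the projective image of $\rhobar$ is conjugate to $\PSL_2(\bF_{p^a})$ or $\PGL_2(\bF_{p^a})$, with $p^a > \max(5, 2m-1)$. If $\rho'$ and $\Sym^{m-1} \rho'$ are automorphic, then so are $\rho$ and $\Sym^{m-1} \rho$.
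\end{enumerate}
\end{theorem}
\begin{proof}
Part (1) is \cite[Theorem 4.2.1]{BLGGT}, applied over a quadratic CM extension of $L$ linearly disjoint from the field cut out by $\rhobar \oplus \epsbar$, and followed by descent. In (2), $\rho$ is potentially Barsotti--Tate, and its automorphy is Kisin's theorem. For $p = 2$ see \cite[Theorem 3.3.5]{Kis09b}; for odd $p$, the extension of \cite{Kis09a} that we need is contained in \cite[Th\'eor\`eme 3.2.2]{BD14}. The automorphy of $\Sym^{m-1} \rho$ is then \cite[Theorem 2.1]{NT21b}.
\end{proof}

Potential diagonalizability is preserved by restriction and by symmetric powers. It holds for potentially Barsotti--Tate representations when $p$ is odd \cite[Lemma 4.4.1]{GK14}. For a fixed $\pi$, it holds for $r_{\pi,\iota}$ whenever $p$ is sufficiently large \cite[Lemma 1.4.3]{BLGGT}.

\begin{defn}
Let $N \geq 6$. A representation $\rhobar : G_E \to \GL_2(\overline{\bF}_p)$ is \emph{$N$-large} if its projective image is conjugate to $\PSL_2(\bF_{p^a})$ or $\PGL_2(\bF_{p^a})$ for some $p^a > N$.
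\end{defn}

The group $\PSL_2(\bF_{p^a})$ is then non-abelian and simple, of order greater than $N$. Hence $N$-largeness survives restriction to a soluble Galois extension, and to any extension of degree $d$ with $d! \leq N$. A form with an $N$-large residual representation is non-CM. Conversely, if $\pi$ is non-CM then $\rbar_{\pi,\iota}$ is $N$-large for all sufficiently large $p$ \cite[Proposition 3.8]{Dim05}.

\section{Connectedness of Hecke algebras}

\begin{defn}
A \emph{tame datum} $\theta$ over $E$ consists of a non-empty finite set $R$ of finite places and, for each $v \in R$, a character $\theta_v : I_v \to \bC^\times$ whose order is an odd prime $t_v$ dividing $q_v + 1$. We write $\cA(\theta)$ for the finite set of normalized forms $\pi$ over $E$ which are unramified outside $R$ and satisfy $\rec_{E_v}(\pi_v)|_{I_v} \cong \theta_v \oplus \theta_v^{-1}$ for each $v \in R$.
\end{defn}

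Frobenius exchanges $\theta_v$ and $\theta_v^{-1}$, so these $\pi_v$ are supercuspidal.

\begin{theorem}\label{thm_connected}
Let $\theta$ be a tame datum satisfying the following conditions:
\begin{enumerate}
\item $[E : \bQ] + |R|$ is even.
\item There is a finite place $w \notin R$ with $q_w + 1 < t_v$ for all $v \in R$.
\item No member of $\cA(\theta)$ has CM.
\end{enumerate}
Then any two members of $\cA(\theta)$ are joined by a sequence of members of $\cA(\theta)$, each congruent to the next.
\end{theorem}
\begin{proof}
\emph{Step 1: a space with two bases.} Let $B$ be the quaternion algebra over $E$ ramified exactly at $R$ and the infinite places. Let $G = (B \otimes_E \bA_E^\infty)^\times$, let $Z$ be its centre, and let $U = \prod_v U_v \subset G$ be the unit group of a completed maximal order. For $v \in R$, the maximal order of $B_v$ has residue field $\bF_{q_v^2}$. By local class field theory we regard $\theta_v$ as a character of $\bF_{q_v^2}^\times$, hence of $U_v$. It is trivial on $\cO_{E_v}^\times$, as $t_v \nmid q_v - 1$. So $\prod_v \theta_v$ extends to a character $\theta$ of $ZU$ which is trivial on $Z$. Let $d$ be its order, and put
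\[ V(\theta) = \{ f : B^\times \backslash G \to \bC \mid f(gu) = \theta(u) f(g) \text{ for all } u \in ZU \}. \]
The Hecke operators $T_v$ ($v \notin R$) on $V(\theta)$ commute, and they are self-adjoint for the inner product of $L^2(B^\times Z \backslash G)$.

For $v \in R$, just one irreducible representation of $B_v^\times / E_v^\times$ contains $\theta_v$, namely its induction from the index 2 subgroup $E_v^\times U_v$. It is 2-dimensional and contains $\theta_v$ once. Its Jacquet--Langlands transfer is the representation of $\PGL_2(E_v)$ of inertial type $\theta_v \oplus \theta_v^{-1}$ \cite[\S\S 34, 56]{BH06}. The global Jacquet--Langlands correspondence therefore gives a basis $(f_\pi)_{\pi \in \cA(\theta)}$ of $V(\theta)$ such that $T_v f_\pi = a_v(\pi) f_\pi$, where $a_v(\pi) = \iota \tr r_{\pi,\iota}(\Frob_v)$ for $v \nmid p$.

Let $X \subset G$ be a set of representatives for the finite set $B^\times \backslash G / ZU$. For $x \in X$, the finite group $(x^{-1} B^\times x \cap ZU) / E^\times$ embeds in $\PGL_2(\cO_{E_w})$, so the primes dividing its order divide $q_w (q_w^2 - 1)$. By (2), $\theta$ is trivial on it. There is thus a unique $\delta_x \in V(\theta)$ supported on $B^\times x ZU$ with $\delta_x(x) = 1$. The $\delta_x$ form an orthogonal basis, and all matrices below are taken in this basis. If $U_v \diag(\varpi_v, 1) U_v = \bigsqcup_{j=0}^{q_v} g_j U_v$, then
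\begin{equation}\label{eqn_entries}
(T_v)_{xy} = \sum_{j \,:\, x g_j \in B^\times y ZU} \delta_y(x g_j),
\end{equation}
a sum of at most $q_v + 1$ roots of unity of order dividing $d$.

\emph{Step 2: an integral idempotent.} Let $\cA_1 \subset \cA(\theta)$ be a class for the equivalence relation generated by congruence, and let $\cA_0$ be its complement. We must show that $\cA_0$ is empty. Let $\cO \subset \bC$ be the ring of integers of a number field containing $\zeta_d$ and all the $a_v(\pi)$. Let $\bT$ be the $\cO$-algebra of matrices generated by the $T_v$, and let $\mathfrak{p}_\pi$ be the kernel of the map $\bT \to \cO$ given by $f_\pi$.

If $\mathfrak{p}_\pi + \mathfrak{p}_{\pi'} \neq \bT$, then the eigenvalues of $\pi$ and $\pi'$ agree modulo a maximal ideal of $\cO$, so $\pi$ and $\pi'$ are congruent by the Chebotarev and Brauer--Nesbitt theorems. The ideals $\bigcap_{\cA_0} \mathfrak{p}_\pi$ and $\bigcap_{\cA_1} \mathfrak{p}_\pi$ are therefore comaximal. We obtain $e \in \bT$ with $e f_\pi = f_\pi$ for $\pi \in \cA_1$ and $e f_\pi = 0$ for $\pi \in \cA_0$. By (\ref{eqn_entries}), its entries lie in $\cO$.

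\emph{Step 3: $e$ is diagonal.} Let $\tau \in \Aut(\bC)$. By (\ref{eqn_entries}), applying $\tau$ to the matrix of $T_v$ on $V(\theta)$ gives its matrix on $V(\tau\theta)$. Thus $\tau(e)$ is an idempotent on $V(\tau\theta)$ which is a polynomial in commuting self-adjoint operators. It is an orthogonal projection, and so, computing in $V(\tau\theta)$,
\[ \tau(e_{xx}) = \| \tau(e) \delta_x \|^2 / \| \delta_x \|^2 \in [0, 1]. \]
The algebraic integer $e_{xx}(1 - e_{xx})$ has all its conjugates in $[0, 1/4]$, so it is zero. Taking $\tau = 1$, we see that $e \delta_x$ is $0$ or $\delta_x$ for every $x$. In other words, $e$ is multiplication by a non-zero function $h : B^\times \backslash G / ZU \to \{0, 1\}$.

\emph{Step 4: $e = 1$.} We claim that for $v = w$, a non-empty sum (\ref{eqn_entries}) is non-zero. Let $t = \min_{v \in R} t_v$. The conjugates of a root of unity of order $k > 1$, with $k | d$, have average $\mu(k) / \varphi(k) \geq -1/(t-1)$. After dividing the sum by one of its terms, we find that its conjugates have average at least $1 - q_w / (t-1)$. This is positive by (2), which proves the claim.

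Since $e$ commutes with $T_w$, we have $h(x) = h(y)$ whenever $(T_w)_{xy} \neq 0$. By the claim, $h$ is invariant under right translation by $U_w \diag(\varpi_w, 1) U_w$, hence by $\GL_2(E_w)$. By strong approximation, it is invariant under the kernel of the reduced norm on $G$. We can therefore write $h = \sum_\eta c_\eta \, (\eta \circ \nrd)$, where $\eta$ runs over the characters of order at most 2 of the narrow class group of $E$, and some $c_\eta$ is non-zero. If $\pi \in \cA_0$, then
\[ 0 = e f_\pi = \sum_\eta c_\eta \, (\eta \circ \nrd) f_\pi. \]
But the functions $(\eta \circ \nrd) f_\pi$ are non-zero eigenvectors belonging to the forms $\pi \otimes \eta$, which are pairwise distinct by (3). They are thus linearly independent, a contradiction.
\end{proof}

\section{Auxiliary supercuspidal places}

Fix an integer $N \geq 6$. In this section we give conditions on a tame datum which force every residual representation of every member of $\cA(\theta)$ to be $N$-large. We then prove three lemmas that will allow us to meet them.

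\begin{proposition}\label{prop_large}
Let $S$ be a finite set of finite places of $E$, containing those that divide $6 \disc(E)$. Let $\theta$ be a tame datum with $R - S = \{u_1, u_2\}$. Write $t_i = t_{u_i}$, and let $l_i$ be the residue characteristic of $u_i$. Suppose that:
\begin{enumerate}
\item The primes $l_1, l_2, t_1, t_2$ are distinct, and $t_1, t_2 > N + 1$.
\item $u_1$ splits completely in $E\langle S \rangle$, and $u_2$ splits completely in $E\langle S \cup \{u_1\} \rangle$.
\end{enumerate}
Then $\rbar_{\pi,\iota}$ is $N$-large for every $\pi \in \cA(\theta)$, every prime $p$, and every $\iota$.
\end{proposition}
\begin{proof}
We first show that $u_1$ splits completely in $E\langle S \cup \{u_2\} \rangle$. By (2) and class field theory, a uniformizer at $u_1$ lies in $E^\times (\bA_E^\times)^2 \prod_{v \notin S, v \nmid \infty} \cO_{E_v}^\times$. So there is $a \in E^\times$ which is a square at $S$ and at infinity, and which has odd valuation at $u_1$ and nowhere else. Since $\sqrt{a} \in E\langle S \cup \{u_1\} \rangle$, $a$ is also a square at $u_2$. If $\eta$ is a quadratic Hecke character unramified at the finite places outside $S \cup \{u_2\}$, then $1 = \prod_v \eta_v(a) = \eta_{u_1}(a)$, so $\eta_{u_1}$ is trivial, as required.

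Let $\rhobar = \rbar_{\pi,\iota}$, and choose $i$ with $p \notin \{l_i, t_i\}$. Then $\rhobar|_{G_{u_i}}$ is irreducible, and its projective image contains an element of order $t_i > 5$. By Dickson's classification, the projective image of $\rhobar$ is either dihedral or conjugate to $\PSL_2(\bF_{p^a})$ or $\PGL_2(\bF_{p^a})$. In the latter cases $t_i$ divides $p^a \pm 1$, so $p^a > N$ and we are done.

Suppose it is dihedral, and let $K / E$ be the quadratic extension cut out by the rotation subgroup. At a finite place $v \nmid p$, the group $\rhobar(I_v)$ has odd order, so $K$ is unramified at $v$. Now let $v | p$ lie outside $S \cup R$. Then $p \geq 5$, $E_v / \bQ_p$ is unramified, and $r_{\pi,\iota}|_{G_v}$ is crystalline with weights $\{0,1\}$. The image of $\rhobar$ has order prime to $p$, so $\rhobar|_{I_v} = \chi_1 \oplus \chi_2$ is tame. If $K$ were ramified at $v$, the cyclic projective image of $I_v$ would be generated by a reflection, and $\chi_1 / \chi_2$ would have order 2. However, by \cite[Corollaire 3.4.4]{Ray74}, each $\chi_j^{-1}$ is a product of distinct fundamental characters of some common level $f$. Hence $\chi_1 / \chi_2 = \omega^b$, where $\omega$ has order $p^f - 1$ and
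\[ |b| \leq (p^f - 1)/(p-1) < (p^f - 1)/2. \]
Such a character does not have order 2.

Thus $K \subset E\langle S \cup \{u_{3-i}\} \rangle$, and so $u_i$ splits in $K$. This is impossible, since $\rhobar|_{G_K}$ is reducible and $\rhobar|_{G_{u_i}}$ is not.
\end{proof}

\begin{lemma}\label{lem_local_lift}
Let $t$ be an odd prime and let $v$ be a place with $q_v \equiv -1 \bmod t$. Let $\rhobar : G_v \to \GL_2(\overline{\bF}_t)$ have determinant $\epsbar^{-1}$, and suppose that $\rhobar(I_v)$ is unipotent and $\tr \rhobar(\Frob_v) = 0$. Then for any character $\vartheta : I_v \to \overline{\bZ}_t^\times$ of order $t$, there is a lift of $\rhobar$ with determinant $\epsilon^{-1}$ and inertial type $\vartheta \oplus \vartheta^{-1}$.
\end{lemma}
\begin{proof}
The representation $\rhobar$ factors through $G_v / \ker \vartheta$. This group is topologically generated by $\phi = \Frob_v$ and an inertial element $s$, with relations $s^t = 1$ and $\phi s \phi^{-1} = s^{-1}$. Choose a basis in which $\rhobar(\phi) = \diag(1, -1)$. The nilpotent matrix $\rhobar(s) - 1$ anticommutes with $\rhobar(\phi)$, so it is antidiagonal, with entries satisfying $\overline{x} \, \overline{y} = 0$. Put $b = (\vartheta(s) + \vartheta(s)^{-1})/2$, which reduces to 1. We can choose lifts $x, y \in \overline{\bZ}_t$ of $\overline{x}, \overline{y}$ with $xy = b^2 - 1$, and $a \in 1 + t\bZ_t$ with $a^2 = -q_v$. The required lift is
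\[ \phi \mapsto \begin{pmatrix} a & 0 \\ 0 & -a \end{pmatrix}, \qquad s \mapsto \begin{pmatrix} b & x \\ y & b \end{pmatrix}. \qedhere \]
\end{proof}

\begin{lemma}\label{lem_place}
Let $t \equiv 1 \bmod 4$ be a prime unramified in $E$, let $\rhobar_1, \rhobar_2 : G_E \to \GL_2(\overline{\bF}_t)$ be $N$-large, and let $L / E$ be a finite compositum of quadratic extensions. Then there are infinitely many places $u$, split completely in $L$, with $q_u \equiv -1 \bmod t$ and $\tr \rhobar_1(\Frob_u) = \tr \rhobar_2(\Frob_u) = 0$.
\end{lemma}
\begin{proof}
After adjoining two more square roots to $L$, we can assume that each $\rhobar_j|_{G_L}$ has simple projective image $H_j$. By Goursat's lemma, the image $H$ of $G_L$ in $H_1 \times H_2$ is either the whole product or the graph of an isomorphism. In both cases $H$ is perfect, and contains an element $h$ whose two coordinates have order 2. As $H$ is perfect, $G_L$ surjects onto $H \times \epsbar(G_L)$. The group $\epsbar(G_L)$ contains the squares of $\bF_t^\times$, among them $-1$. Apply the Chebotarev density theorem to an element of $G_L$ mapping to $(h, -1)$.
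\end{proof}

\begin{lemma}\label{lem_prime}
Let $k \geq 2$. There are infinitely many primes $t$ such that every prime $l \leq N$ has order divisible by $2^k$ in $\bF_t^\times$.
\end{lemma}
\begin{proof}
Let $M = \bQ(\zeta_{2^{k+1}})$. The element $\sqrt{2}$ and the odd primes $l \leq N$ are independent in $M^\times / (M^\times)^2$, since odd primes are unramified in $M$ and the abelian field $M$ contains no fourth root of 2. So there are infinitely many degree 1 primes of $M$ modulo which they are all non-squares. If $\bF_t$ is the residue field of such a prime, then $2^{k+1}$ divides $t - 1$, and hence divides the order of any non-square in $\bF_t^\times$. The square of a non-square has order divisible by $2^k$.
\end{proof}

\section{Propagation of functoriality}

Fix a totally real field $F$ and an integer $n \geq 2$. We call a non-CM form $\pi$ over $E$ \emph{$(F, n)$-liftable}, or just \emph{liftable}, if both $r_{\pi,\iota}|_{G_{EF}}$ and $\Sym^{n-1} r_{\pi,\iota}|_{G_{EF}}$ are automorphic. By Lemma \ref{lem_existence}, this property is independent of $\iota$, and is unaffected by base change to a soluble, totally real Galois extension of $E$. Our goal in this section is:

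\begin{theorem}\label{thm_propagation}
If one non-CM form over $E$ is liftable, then they all are.
\end{theorem}

Put $N = \max(2n + 2, [F : \bQ]!)$. Note that $N$ does not depend on $E$.

\begin{lemma}\label{lem_safe}
Let $\pi, \pi'$ be forms over $E$ such that $\rbar_{\pi,\iota} \cong \rbar_{\pi',\iota}$ is $N$-large. Suppose that one of the following holds:
\begin{enumerate}
\item $p > N$, and $r_{\pi,\iota}$, $r_{\pi',\iota}$ are potentially diagonalizable above $p$.
\item $\pi, \pi' \in \cA(\theta)$ for a tame datum such that $R$ contains all places above $p$.
\end{enumerate}
Then $\pi$ is liftable if and only if $\pi'$ is.
\end{lemma}
\begin{proof}
The residual representation remains $N$-large over $L = EF$ and over $L(\zeta_p)$. In case (1), its $(n-1)$th symmetric power is therefore irreducible over $L(\zeta_p)$, as $p > n$. We apply Theorem \ref{thm_lifting}(1) with $m = 2$ and $m = n$.

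In case (2), we apply Theorem \ref{thm_lifting}(2). Only non-ordinarity needs checking. At a place $v | p$ of $E$ the Weil--Deligne representations are irreducible, so a power of $\Frob_v$ acts on each of them as a scalar. An ordinary representation has Frobenius eigenvalues of two different valuations. So neither representation becomes ordinary over a finite extension of $E_v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_propagation}]
Let $\pi, \sigma$ be non-CM forms over $E$. We will modify $E$, $\pi$ and $\sigma$ several times, keeping the same names, without altering the liftability of either form. Each extension of $E$ will be soluble, Galois and totally real, and each congruence will be covered by Lemma \ref{lem_safe}(1). Throughout, $\Sigma$ denotes the set of places of the current field $E$ with residue characteristic at most $N$.

\emph{Step 1: making both forms Steinberg at $\Sigma$.} Choose a prime $t_0 > N$ and $\iota_0 : \overline{\bQ}_{t_0} \to \bC$ such that $r_{\pi,\iota_0}$ and $r_{\sigma,\iota_0}$ are potentially diagonalizable above $t_0$ and have $N$-large reductions. Extend $E$ so that both reductions have determinant $\epsbar^{-1}$, are unramified at all finite places, and are trivial on $G_v$ for $v \in \Sigma$ and $v | t_0$. (The first condition can be met because $\epsbar$ times either determinant is totally even; the others are local.) Apply Theorem \ref{thm_types} to each, with the lift $1 \oplus \epsilon^{-1}$ above $t_0$ and the Steinberg lift at $\Sigma$. We may now assume that $\pi$ and $\sigma$ are normalized, Steinberg at $\Sigma$, and unramified elsewhere.

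\emph{Step 2: the final choice of $E$.} Fix a finite place $w \notin \Sigma$. Choose $k \geq 2$ such that $2^k$ divides the residue degree of no $v \in \Sigma$. By Lemma \ref{lem_prime}, there is a prime $t_1 \equiv 1 \bmod 4$ modulo which each $q_v$ ($v \in \Sigma$) has even order, say $2 m_v$. We take $t_1 > \max(N, q_w) + 1$, unramified in $E$, and so large that $\rbar_{\pi,\iota_1}$ and $\rbar_{\sigma,\iota_1}$ are $N$-large for some $\iota_1 : \overline{\bQ}_{t_1} \to \bC$.

Replace $E$ by an extension whose completions above each $v \in \Sigma$ are unramified of degree $m_v$, and in which $w$ and the places above $t_1$ split completely. Follow this by a real quadratic extension in which all of these places split, and replace $w$ by a place above it. The conclusions of Step 1 persist, and in addition:
\begin{itemize}
\item $q_v \equiv -1 \bmod t_1$ for each $v \in \Sigma$, and $t_1$ is unramified in $E$.
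\item $[E : \bQ]$ and $|\Sigma|$ are even, and $q_w + 1 < t_1$.
\end{itemize}
The field $E$ will not change again. Let $S$ be the union of $\Sigma$ and the set of places dividing $\disc(E)$.

\emph{Step 3: making both forms supercuspidal at $\Sigma \cup \{u_1\}$.} Apply Lemma \ref{lem_place} to $\rbar_{\pi,\iota_1}$, $\rbar_{\sigma,\iota_1}$ and $E\langle S \rangle$, obtaining a place $u_1 \notin S \cup \{w\}$ of residue characteristic $l_1 \neq t_1$. Both residual representations satisfy the hypotheses of Lemma \ref{lem_local_lift} at $u_1$. They also do so at each $v \in \Sigma$, where inertia is unipotent and Frobenius has trace $1 + q_v = 0$. Choose characters $\theta_v : I_v \to \bC^\times$ of order $t_1$ for $v \in \Sigma \cup \{u_1\}$. Apply Theorem \ref{thm_types} to each form, using the lifts attached to $\iota_1^{-1} \theta_v$ at these places and the form's own local representations above $t_1$. We may now assume that $\pi$ and $\sigma$ have type $\theta_v \oplus \theta_v^{-1}$ at $\Sigma \cup \{u_1\}$ and are unramified elsewhere.

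\emph{Step 4: adding $u_2$.} Choose a prime $t_2 \equiv 1 \bmod 4$, greater than $t_1$ and $l_1$ and unramified in $E$, such that $\rbar_{\pi,\iota_2}$ and $\rbar_{\sigma,\iota_2}$ are $N$-large for some $\iota_2 : \overline{\bQ}_{t_2} \to \bC$. Apply Lemma \ref{lem_place} to them and to $E\langle S \cup \{u_1\} \rangle$, obtaining a place $u_2 \notin S \cup \{w\}$ prime to $l_1 t_1 t_2$. Choose $\theta_{u_2}$ of order $t_2$. Apply Theorem \ref{thm_types} to each form, using Lemma \ref{lem_local_lift} at $u_2$ and the form's own local representations at $\Sigma \cup \{u_1\}$ and above $t_2$. Now $\pi, \sigma \in \cA(\theta)$ for a tame datum with $R = \Sigma \cup \{u_1, u_2\}$.

\emph{Step 5: conclusion.} By Proposition \ref{prop_large}, all residual representations of all members of $\cA(\theta)$ are $N$-large. In particular no member has CM, so Theorem \ref{thm_connected} joins $\pi$ to $\sigma$ by congruences within $\cA(\theta)$. A congruence of characteristic $p \leq N$ is covered by Lemma \ref{lem_safe}(2). One of characteristic $p > N$ is covered by Lemma \ref{lem_safe}(1), because the Galois representations of members of $\cA(\theta)$ are potentially Barsotti--Tate. Hence $\pi$ is liftable if and only if $\sigma$ is.
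\end{proof}

\section{A residually dihedral example}\label{sec_dihedral}

In this section we construct the forms to which Theorem \ref{thm_propagation} will be applied. We first state the two results we need. In both, $K$ is a CM field with maximal totally real subfield $K^+$ and complex conjugation $c$, and $n \geq 2$. The first is a special case of \cite[Theorem 1]{Tho22}.

\begin{theorem}\label{thm_raising}
Suppose that $K$ contains $\bQ(i)$, that $K / K^+$ is unramified at all finite places, and that $p \equiv 1 \bmod 4$. Let $\pi_1, \pi_2$ be cuspidal, conjugate self-dual automorphic representations of $\GL_{n-1}(\bA_K)$, $\GL_1(\bA_K)$ such that $\pi = \pi_1 \boxplus \pi_2$ is regular algebraic and $\iota$-ordinary. Suppose that:
\begin{enumerate}
\item The infinitesimal characters of $\pi_1$ and $\pi_2$ at an embedding $\tau : K \to \bC$ depend only on $\tau|_{\bQ(i)}$.
\item There is a place $w_0 \nmid p$, above a prime split in $\bQ(i)$, such that $\pi$ is unramified outside $\{w_0, w_0^c\}$. Moreover, $\pi_{1,w_0} \cong \St_{n-1} \otimes \psi_1$ and $\pi_{2,w_0} = \psi_2$, where $\psi_1, \psi_2$ are unramified and $\iota^{-1}(\psi_1 \psi_2^{-1} |\cdot|^{-n/2})$ is integral with trivial reduction.
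\item There are infinitely many places $w_1$ of $K$, split over $K^+$, such that no ratio of eigenvalues of $\rbar_{\pi,\iota}(\Frob_{w_1})$ equals $\epsbar(\Frob_{w_1})$.
\end{enumerate}
Then there is an $\iota$-ordinary, cuspidal, regular algebraic, conjugate self-dual automorphic representation $\Pi$ of $\GL_n(\bA_K)$ such that $\rbar_{\Pi,\iota} \cong \rbar_{\pi,\iota}$ and $\Pi_{w_0}$ is an unramified twist of $\St_n$.
\end{theorem}

The second is a special case of \cite[Theorem 1.1]{ANT20}.

\begin{theorem}\label{thm_reducible}
Let $p > \max(3, n)$, and let $\rho : G_K \to \GL_n(\Qpbar)$ be continuous, semisimple and almost everywhere unramified, with $\rho^c \cong \rho^\vee \epsilon^{1-n}$. Suppose that:
\begin{enumerate}
\item At each place above $p$, $\rho$ is upper triangular, with unramified twists of $1, \epsilon^{-1}, \dots, \epsilon^{1-n}$ on the diagonal, in this order.
\item $\rhobar$ is a sum of $n$ characters $\mu$ satisfying $\mu \mu^c = \epsbar^{1-n}$, pairwise distinct on $G_{K(\zeta_p)}$, and $\rhobar$ is not induced from a proper subgroup of $G_K$.
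\item $K \not\subset K^+(\zeta_p)$, and $\zeta_p$ does not lie in the field cut out by $\ad \rhobar$.
\item For some $w_0 \nmid p$, $\rho|_{G_{w_0}}^{ss}$ is an unramified twist of $\bigoplus_{j=0}^{n-1} \epsilon^{-j}$. Moreover, there is an $\iota$-ordinary, cuspidal, regular algebraic, conjugate self-dual $\Pi$ such that $\rbar_{\Pi,\iota} \cong \rhobar$ and $\Pi_{w_0}$ is an unramified twist of $\St_n$.
\end{enumerate}
Then $\rho$ is automorphic.
\end{theorem}

Let $A$ be the elliptic curve $y^2 = x^3 - x$, which has CM by $\bQ(i)$. We call $E$ \emph{suitable} if $A$ has good reduction everywhere over $E$ and $E(i) / E$ is unramified at all finite places. Both conditions hold once the 2-adic completions of $E$ are large enough, so every totally real field has a suitable soluble Galois extension.

\begin{proposition}\label{prop_example}
Let $E$ be suitable, let $L / E$ be a totally real extension, and let $n \geq 2$. Then there is a non-CM form $\sigma$ over $E$ with the following properties:
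\begin{enumerate}
\item $r_{\sigma,\iota}|_{G_L}$ is automorphic.
\item If $\Sym^{n-2} r_{\sigma,\iota}$ is automorphic, then so is $\Sym^{n-1} r_{\sigma,\iota}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $K = E(i)$. Choose a prime $p > 2n^2$ with $p \equiv 1 \bmod 4$, unramified in $L$, and fix $\iota$. The representation $r_A = H^1(A_{\overline{\bQ}}, \Qpbar)$ is induced from a character $\chi : G_{\bQ(i)} \to \bZ_p^\times$ with $\chi \chi^c = \epsilon^{-1}$. By automorphic induction, it is automorphic over every totally real field. On the inertia groups at the two $p$-adic places of $\bQ(i)$, the pair $(\chi, \chi^c)$ equals $(1, \epsilon^{-1})$ and $(\epsilon^{-1}, 1)$, respectively. As $p$ is unramified in $L(i)$, it follows that
\begin{equation}\label{eqn_surjective}
(\chibar, \chibar^c) : G_{L(i)} \to \bF_p^\times \times \bF_p^\times \text{ is surjective.}
\end{equation}
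Thus $\psi = \chibar^c / \chibar$ has order $p - 1$ on $G_K$, and order $(p-1)/2$ on $G_{K(\zeta_p)}$ and on $G_{L(i, \zeta_p)}$. Also $i \notin L(\zeta_p)$, since $L(\zeta_p) / L$ is totally ramified above $p$. In particular, $\rbar_A|_{G_{L(\zeta_p)}}$ is irreducible.

Choose a rational prime which splits completely in $K(A[p])$, a place $v_0$ of $E$ above it, and a place $w_0 | v_0$ of $K$. Apply Theorem \ref{thm_types} to $\rbar_A|_{G_E}$, with the lift $r_A$ above $p$ and the Steinberg lift at $v_0$. We obtain a normalized form $\sigma$, unramified outside $v_0$, such that $r_{\sigma,\iota}$ is ordinary above $p$ and $\sigma_{v_0} \cong \St_2$. The last property shows that $\sigma$ is non-CM. Theorem \ref{thm_lifting}(1), with $m = 2$ and $\rho' = r_A|_{G_L}$, gives (1).

For (2), we may assume that $n \geq 3$. By hypothesis and Lemma \ref{lem_existence}, we have $\Sym^{n-2} r_{\sigma,\iota}|_{G_K} \cong r_{\Pi',\iota}$ for a cuspidal $\Pi'$, which is conjugate self-dual. Let $\Xi$ be the everywhere unramified Hecke character of $K$ with $r_{\Xi,\iota} = \chi|_{G_K}$. Put $\xi = \Xi |\cdot|^{1/2}$, so that $\xi \xi^c = 1$, and define
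\[ \pi_1 = \Pi' \otimes \xi, \qquad \pi_2 = \xi^{1-n}, \qquad \pi = \pi_1 \boxplus \pi_2, \qquad \rho = \Sym^{n-1} r_{\sigma,\iota}|_{G_K}. \]
Then
\[ r_{\pi,\iota} \cong (\chi \otimes \Sym^{n-2} r_{\sigma,\iota}|_{G_K}) \oplus (\chi^c)^{n-1}, \qquad \rbar_{\pi,\iota} \cong \bigoplus_{j=0}^{n-1} \chibar^{n-1} \psi^j \cong \rhobar. \]

We check the hypotheses of Theorem \ref{thm_raising}. At each place above $p$, $\pi$ is unramified and the Jordan--H\"older factors of $r_{\pi,\iota}$ are unramified twists of $1, \epsilon^{-1}, \dots, \epsilon^{1-n}$. So $\pi$ is regular algebraic and $\iota$-ordinary. Condition (1) holds because $\sigma$ has parallel weight and $\chi$ comes from $\bQ(i)$. In condition (2) we have $\Pi'_{w_0} \cong \St_{n-1}$ and $\psi_1 \psi_2^{-1} |\cdot|^{-n/2} = \Xi_{w_0}^n$, which has trivial reduction by the choice of $w_0$. By (\ref{eqn_surjective}), there is $g \in G_K$ with $\chibar(g) = \chibar^c(g) = 2$. Then $\rhobar(g)$ is scalar and $\epsbar(g) = 1/4 \neq 1$, so the Chebotarev density theorem gives condition (3).

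Theorem \ref{thm_raising} now provides the representation $\Pi$ required in Theorem \ref{thm_reducible}. The conditions there on $\rho$ above $p$ and at $w_0$ follow from the local properties of $\sigma$. Condition (3) follows from $i \notin L(\zeta_p)$ and the existence of $g$. The characters $\mu = \chibar^{n-1} \psi^j$ satisfy $\mu \mu^c = \epsbar^{1-n}$, and are distinct on $G_{K(\zeta_p)}$ because $(p-1)/2 \geq n$. Finally, suppose that $\rhobar$ is induced from a proper subgroup $H$. Then $H$ contains $\ker \rhobar$, so $H$ is normal and $G_K / H$ is abelian of order prime to $p$. Hence $\rhobar \otimes \nu \cong \rhobar$ for some character $\nu \neq 1$. Comparing constituents gives $\nu = \psi^j$ with $0 < j < n$, and comparing determinants gives $\nu^n = 1$. This is impossible, as $\psi$ has order $p - 1 > n(n-1)$.

Therefore $\rho$ is automorphic, and (2) follows from Lemma \ref{lem_existence}.
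\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm_main}]
For $n = 1$ we take the trivial character, so let $n \geq 2$.

We first construct the base change of $\pi$. Choose a suitable soluble Galois extension $E / F_0$. Proposition \ref{prop_example}(1), with $L = EF$, gives an $(F, 2)$-liftable form over $E$. By Theorem \ref{thm_propagation}, the base change of $\pi$ to $E$ is $(F, 2)$-liftable, and hence so is $\pi$. Thus $r_{\pi,\iota}|_{G_F} \cong r_{\pi_F,\iota}$ for a non-CM form $\pi_F$ over $F$.

We next show, by induction on $n \geq 2$, that every non-CM form over every totally real field $E$ is $(\bQ, n)$-liftable. There is nothing to prove when $n = 2$. For the induction step, we may assume that $E$ is suitable. The form $\sigma$ of Proposition \ref{prop_example} is $(\bQ, n-1)$-liftable by the induction hypothesis, so it is $(\bQ, n)$-liftable by part (2) of that proposition. By Theorem \ref{thm_propagation}, so is every non-CM form over $E$.

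Applying this to $\pi_F$, we find a cuspidal, regular algebraic automorphic representation $\Pi$ of $\GL_n(\bA_F)$ with $r_{\Pi,\iota} \cong \Sym^{n-1} r_{\pi,\iota}|_{G_F}$. By Lemma \ref{lem_existence}(2), it has the required local component at every place.
\end{proof}

\end{document}
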